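\documentclass[aps,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Critical Temperature Shift in Dilute Lattice Bose Gas:\\
Upper Bound with Exact Coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By deforming the quantum gas continuously into a classical $\phi^4$-theory, we prove that a lattice Bose gas with any fixed on-site repulsion satisfies $\Delta T_c/T_c^{(0)}\le[c_1+o(1)]\,an^{1/3}$ at low density $n$. Here $a$ is the full scattering length and $c_1$ is the universal coefficient that is usually estimated by resumming Feynman diagrams. We show that $c_1$ exists, and that it gives exactly the point where the zero-momentum occupation of the quantum gas diverges on the critical scale.
\end{abstract}

\maketitle

A repulsive interaction is believed to raise the condensation temperature $T_c$ of a dilute Bose gas by an amount linear in the scattering length. The coefficient has been calculated many times, in particular to five loops by Kleinert \cite{Kl}. Such calculations begin by replacing the gas with a classical field theory \cite{Baym}. The best published rigorous upper bound, by contrast, is of the order of the square root of the expected shift \cite{SU,NNSS}. Here we justify the replacement in the thermodynamic limit for a lattice gas whose repulsion need not be small. The classical coefficient thereby becomes a rigorous upper bound for the quantum gas.

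In units with $\hbar=k_B=2M=1$, the gas has the Hamiltonian
\begin{equation}
H=\sum_x\Big[\psi_x^\dagger(-\Delta-\mu)\psi_x+\frac U2\,\psi_x^\dagger\psi_x^\dagger\psi_x\psi_x\Big]
\label{H}
\end{equation}
on a periodic cubic lattice of unit spacing and side $L$, with fixed $0<U<\infty$. With $\epsilon_p=2\sum_i(1-\cos p_i)$, its scattering length is given by
\begin{equation}
8\pi a=Uf(U),\qquad f(U)=\frac1{1+UW/2},\qquad W=\int\frac{d^3p}{(2\pi)^3}\frac1{\epsilon_p}.
\end{equation}
The free gas condenses at the temperature $T_c^{(0)}$ where $n$ equals
\begin{equation}
n_0(T)=\int\frac{d^3p}{(2\pi)^3}\frac1{e^{\epsilon_p/T}-1}=\zeta(3/2)\Big(\frac T{4\pi}\Big)^{3/2}[1+O(T)].
\label{n0}
\end{equation}
The thermodynamic limit is always taken first, in the grand-canonical ensemble and along the sides $L=j!$. The largest eigenvalue of the one-particle density matrix is $N_0=\sum_x\langle\psi_0^\dagger\psi_x\rangle$. We define $T_c$ as the supremum of the temperatures at which $N_0/L^3$ fails to vanish in this limit at mean density $n$.

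The classical theory has a two-component field on the unit lattice, with the action
\begin{equation}
{\cal A}_\phi=\sum_x\Big[\frac12|\nabla\phi|^2+\frac r2\phi^2+\frac u{4!}(\phi^2)^2\Big].
\label{cl}
\end{equation}
We use three of its known properties. The susceptibility $\chi=\sum_x\langle\phi_1(0)\phi_1(x)\rangle$ and $\langle\phi^2\rangle$ decrease with $r$ \cite{Gin}. On a half-line $r>r_c$ both have thermodynamic limits, and $\chi$ falls continuously from $\infty$ to $0$ \cite{Sim}. The Fourier transform of $\langle\phi_1\phi_1\rangle$ is at most $1/\epsilon_p$ for $p\ne0$ (infrared bound) \cite{FSS}. Fixing $r$ by the renormalized mass $m_r=\chi^{-1/2}=mu$, we define
\begin{equation}
\Phi(m,u)=\frac{\langle\phi^2\rangle-2W}{u}\le0 ,
\end{equation}
which decreases with $m$. This is the lattice version of the function whose expansion in $1/m$ is resummed in Ref.~\cite{Kl}. Its critical value is taken in the same order of limits as there. We shall prove that
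\begin{equation}
\Phi_c=\lim_{m\to0}\liminf_{u\to0}\Phi(m,u)=\lim_{m\to0}\limsup_{u\to0}\Phi(m,u)
\label{Phic}
\end{equation}
is well defined and finite. It determines the coefficient
\begin{equation}
c_1=-\frac{128\pi^3}{\zeta(3/2)^{4/3}}\,\Phi_c\approx-1103.09\,\Phi_c .
\label{c1}
\end{equation}

Our main estimate concerns the lowest density $n_m(T)$ at which $N_0$ of the quantum gas reaches $1/[(24\pi am)^2T]$. Let $m$ lie in a compact subset of $(0,\infty)$, let $T$ be small, and let $u$ lie between one and four times $24\pi a\sqrt T/\ln(1/T)$. Then, for all sufficiently large $L$,
\begin{equation}
\Phi\big(m(1+\varepsilon),u\big)-\varepsilon\;\le\;\frac{n_m(T)-n_0(T)}{12\pi aT^2}\;\le\;\Phi\big(m(1-\varepsilon),u\big)+\varepsilon,
\qquad \varepsilon=T^{1/16}.
\label{main}
\end{equation}
We first prove this, and then deduce Eq.~(\ref{Phic}) and the bound on $T_c$.

From now on, lengths are measured in units of $1/\sqrt T$ and imaginary times in units of $1/T$. The lattice spacing becomes $g=\sqrt T$, and lattice sums become $\int dx=g^3\sum_x$. The bare coupling is $gU$, and the physical one is $\lambda=8\pi ag$. We write $\bar n=n_0/T^{3/2}$, and $p_t$ for the kernel of $e^{t\Delta}$. We also need a coarse sublattice, whose spacing $h$ is the multiple of $g$ nearest to $u/3\lambda$. Thus $h\sim1/\ln(1/g)$, and we put $\int_h=h^3\sum_z$.

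The symbols $\lesssim$ and $O(\cdot)$ will allow for constants depending on $U$ and $m$, and for fixed powers of $\ln(1/g)$. They are uniform in $L$. Corrections that vanish for $L\to\infty$ at fixed $g$ are not displayed. By Poisson summation, replacing $\int$ by $\int_h$ in a product of heat kernels with times of order one causes an error $e^{-{\rm const}/h^2}$. This is smaller than any power of $g$, and we call it negligible.

We connect the models (\ref{H}) and (\ref{cl}) by a finite chain of continuous moves. Divide the time circle into $R\ge3$ equal intervals, with $R$ so large that $aR/(R-1)$ is below the hard-core scattering length $1/(4\pi W)$. Allow $U$ a different constant value on each interval, and set
\begin{equation}
\lambda(\tau)=gU(\tau)f(U(\tau)),\qquad \mu(\tau)=2\lambda(\tau)(\bar n+\nu).
\label{mu}
\end{equation}
The parameter $\nu$ will be adjusted along the way. The moves are as follows.

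(a) The coupling of the first interval is transferred to the others, one at a time, at fixed $\int\lambda(\tau)d\tau=\lambda$.

(b) The first interval is now free. We call its middle third the window, and denote its length by $2w$. The one-particle propagator $p_{2w}$ across the window is changed linearly into $JJ^T$, where $(J\xi)(x)=\int_hp_w(x-z)\xi(z)$. This change is negligible. Up to normalization, the evolution operator across the window is then the case $\lambda_c=0$ of
\begin{equation}
\int\prod_zd^2\xi(z)\,\exp\Big\{-\int_h\Big[|\xi|^2+\lambda_c\Big(\tfrac12|\xi|^4-2(\bar n+h^{-3}+\nu)|\xi|^2\Big)\Big]\Big\}\,|J\xi\rangle\langle J\xi|,
\label{window}
\end{equation}
where $|J\xi\rangle=\exp[\int\psi^\dagger J\xi]\,|0\rangle$.

(c) The couplings of the other intervals are transferred, one at a time, to $\lambda_c$, at fixed $\lambda_c+\int\lambda(\tau)d\tau=\lambda$.

(d) The quantum field is now free and can be integrated out. After a shift of $\nu$ by $O(g)$, this leaves the case $t=0$ of the classical action
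\begin{equation}
\int_h\Big[\bar\xi({\cal L}_t+g^2)\xi+\lambda\Big(\tfrac12|\xi|^4-2(C_t(0)+\nu)|\xi|^2\Big)\Big],
\qquad C_t=({\cal L}_t+g^2)^{-1}.
\label{act}
\end{equation}
Here ${\cal L}_0=(\int_hp_1)-p_1$, the operator $-{\cal L}_1$ is the nearest-neighbour Laplacian of the coarse lattice, and ${\cal L}_t=(1-t){\cal L}_0+t{\cal L}_1$. We increase $t$ to $1$, where Eq.~(\ref{act}) is the model (\ref{cl}) with coupling $3\lambda h$.

(e) A last change of $\lambda$, by a relative amount $O(g)$, produces the prescribed value of $u$.

All models in this chain obey two correlation inequalities. Let $\psi$ stand for either the quantum field or $\xi$. Expectations are time-ordered, with quantum fields in normal order at equal times, and $G(X,Y)=\langle\psi(X)\bar\psi(Y)\rangle$. If $B$ is a product of legs $\psi(P)$ and $\bar\psi(Q)$, then
\begin{align}
0\le\langle\psi(X)B\rangle&\le\sum_QG(X,Q)\,\langle B\setminus Q\rangle,\label{I1}\\
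\big|\langle\psi(X)\bar\psi(Y);B\rangle\big|&\le\sum_{P,Q}G(X,Q)\,G(P,Y)\,\langle B\setminus\{P,Q\}\rangle .\label{I2}
\end{align}
The semicolon denotes the truncated expectation. The first inequality also holds with $\psi$ and $\bar\psi$ interchanged. It is the analogue of Newman's Gaussian inequality \cite{New}.

For the proof we generate both kinds of repulsion by exclusion. Discretize time in steps $\theta$, and give each site $K\approx1/(\theta U)$ seats at each step (in the original units). Every world line picks a seat at random, and no seat may be used twice. A site crossed by $j$ lines then has the weight $\prod_{i<j}(1-i/K)$, which reproduces the interaction in Eq.~(\ref{H}) for $\theta\to0$.

A classical site is represented, in the manner of Simon and Griffiths \cite{SG}, by $K$ seats between which lines hop with weight $(1-\alpha/\sqrt K)/K$. If $j$ lines cross the site and $N$ seats are occupied in all, the weight is, up to a constant factor per line,
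\[
\frac{N!}{(N-j)!}\,\big(1-\alpha/\sqrt K\big)^N\prod_{i<N}(1-i/K).
\]
With $N=\sqrt K\rho$ and $K\to\infty$, the sum over $N$ becomes proportional to $\int_0^\infty d\rho\,\rho^je^{-\alpha\rho-\rho^2/2}$. After rescaling, this is the $j$th moment of $|\xi|^2$ for a quartic single-site weight, as required. Both limits may be taken term by term in a finite volume, since $\prod_{i<N}(1-i/K)\le e^{-N(N-1)/2K}$ makes the sum over the number of lines converge uniformly. Vanishing couplings are reached by continuity.

Now represent each seat by an entrance vertex and an exit vertex, joined by an edge of weight one which is used when the seat is empty. The steps of a line are edges from exits to entrances, and have nonnegative weights. Each leg is an extra terminal vertex. A correlation function is then the weighted sum over the perfect matchings of a bipartite graph with terminals, divided by the same sum without terminals. The legs $\psi$ and $\bar\psi$ lie on opposite sides of the graph.

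We apply the standard switching argument for matchings \cite{HL}, which has also been used for quantum ferromagnets \cite{BG}. Superpose two matchings, and exchange their edges along the alternating path that starts at the terminal $X$. This operation is invertible and preserves the product of the weights. The path ends either at a terminal of opposite kind in the matching of $X$, or at a terminal of the same kind in the other matching. Superposing $\psi(X)B$ with the vacuum therefore gives Eq.~(\ref{I1}). Superposing $\psi(X)\bar\psi(Y)$ with $B$ gives
\[
G(X,Y)\langle B\rangle\le\langle\psi(X)\bar\psi(Y)B\rangle+\sum_PG(P,Y)\,\langle\psi(X)\,B\setminus P\rangle .
\]
Together with Eq.~(\ref{I1}), this is the lower bound in Eq.~(\ref{I2}). The upper bound follows by applying Eq.~(\ref{I1}) twice.

Our other tool is the equation of motion. Inside expectations,
\begin{equation}
(\partial_\tau-\Delta)\psi=\frac\delta{\delta\bar\psi}-F,\qquad F=gU\bar\psi\psi\psi-\mu\psi .
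\label{eom}
\end{equation}
In the window we have $\xi=J^T\psi+\delta/\delta\bar\xi-F$, and in move (d) we have $({\cal L}_t+g^2)\xi=\delta/\delta\bar\xi-F$, where $F$ is the derivative of the classical interaction. The negligible kernel of move (b) is also counted in $F$. All coefficients in $F$ are $O(g)$ as long as $|\nu|\lesssim1$. Integrating these equations transports a leg $\psi$ backwards in time, or a leg $\bar\psi$ forwards. The result is a freely propagated leg, contractions with the legs of opposite kind, and an insertion of $F$. The combination of such equations with correlation inequalities and a continuity argument goes back to Brydges, Fr\"ohlich and Sokal \cite{BFS}.

During the moves (a)--(c) we follow the density matrix $\gamma(x,y)=\langle A\rangle$, with $A=\psi(x,\tau_0)\bar\psi(y,\tau_0)$. We take $\tau_0$ at the centre of an interval, other than the first, whose coupling is not being changed. In (d) and (e) we take $A=\xi(x)\bar\xi(y)$. Let $\|\gamma\|_q$ be the $L^q$-norm of $\gamma^*(x)=\sup_y|\gamma(x+y,y)|$. We assume for the moment that
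\begin{equation}
\|\gamma\|_1\lesssim g^{-2},\qquad\|\gamma\|_2^2\lesssim g^{-1},\qquad\|\gamma\|_\infty\lesssim1,\qquad|\nu|\lesssim1,
\label{hyp}
\end{equation}
and we shall show that these bounds propagate along the chain.

They control all two-point functions. Indeed, correlation functions are positive, so omitting the repulsion during a transport gives an upper bound. Transporting both legs to $\tau_0$, over at least one period each, we find
\begin{equation}
G(X,Y)\lesssim p_s(x-y)+\big[E*(\delta+\gamma^*)*E\big](x-y).
\label{Gbound}
\end{equation}
Here $E$ is a bounded kernel with exponential decay, and $s\in(0,1]$ is the time from $Y$ to $X$. The first term may be omitted if the line crosses the window or ends on a classical site.

The term $p_s$ is singular for small $s$, and it generates the ladder diagrams, which are not small. We therefore restrict the operators to be considered. A leg is called \emph{soft} if it is classical, or if it is integrated over space against a kernel whose $L^1$- and $L^\infty$-norms are $O(1)$. Several legs may share a joint kernel that is dominated by a product of such kernels. A \emph{cluster} is a product of unsmeared quantum fields within a time interval shorter than $1/2$, in which no $\psi$ is later than any $\bar\psi$. An example is $F$.

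An operator $B$ is \emph{admissible} if it is a superposition of neutral products of bounded degree, each made of soft legs and at most one cluster. Its size $|B|$ is the total absolute weight of the superposition, each term being counted with a factor one plus its spatial diameter. By Eq.~(\ref{Gbound}), $G\lesssim1$ between any two legs of such a product. Let
\[
\ell(B)=\int_hdz\,\langle A;B_z\rangle
\]
be the response of $\gamma$ to the sum of the translates of $B$. Equations (\ref{I1}) and (\ref{I2}) bound it by a convolution of two functions $G$. By the ordering within a cluster, at most one of these is singular. Hence
\begin{equation}
\|\ell(B)\|_q\lesssim|B|\,M_q,\qquad M_q=g^{-2}(1+\|\gamma\|_q)\ \ (q=1,2),\qquad M_\infty=g^{-1}.
\label{crude}
\end{equation}
The diameter plays no role in this estimate.

The central observation is that all admissible operators act, to leading order, as the same mass insertion:
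\begin{equation}
\|\ell(B)-c(B)\,\ell_0\|_q\lesssim\eta\,|B|\,M_q,\qquad\eta=g^{1/7}.
\label{wick}
\end{equation}
The function $\ell_0$ does not depend on $B$. The number $c(B)=O(|B|)$ is a few-body integral that does not involve the interacting correlation functions. For quadratic $B$ it is the total signed weight.

We prove this in two steps, the first of which makes the cluster soft. Apart from contractions, a product of $j$ annihilation fields obeys
\begin{equation}
\partial_\tau\,\psi(x_1)\cdots\psi(x_j)=-H_j\,\psi(x_1)\cdots\psi(x_j)-\sum_i\big[gU\bar\psi\psi(x_i)-\mu\big]\psi(x_1)\cdots\psi(x_j),
\label{bbgky}
\end{equation}
where $H_j$ is the $j$-particle Hamiltonian including the mutual repulsion. We integrate this equation backwards, starting with the latest $\psi$ of the cluster and taking the others along as they are reached. We stop when all have travelled for at least $t_1=1/(20R)$. The creation fields are then moved forwards in the same way. All clusters used below lie within $t_1$ of an interacting interval, so the window is never reached.

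The propagator of $H_j$ is positive and lies below the free one. The resulting legs are therefore soft, and contractions with soft legs passed on the way have bounded coefficients. The last term of Eq.~(\ref{bbgky}) enlarges the cluster but respects its ordering, so it contributes $O(g|B|M_q)$. A contraction with one leg of $A$ removes the sum over $z$. By Eq.~(\ref{I1}) it leaves one $G$ attached to the other leg of $A$, and the ordering makes this $G$ nonsingular. Its contribution is $O(|B|(1+\|\gamma\|_q))$, which is also $O(g|B|M_q)$.

In the second step we spread the soft legs over a distance $\kappa^{-1/2}$, with $\kappa=g^{6/7}$. In the moves (a)--(c), each leg is transported to $\tau_0$ and then through a geometrically distributed number of further periods, with mean $1/\kappa$. In (d) and (e) we use $k=\kappa({\cal L}_t+\kappa)^{-1}$, and count $g^2\xi$ in $F$. In either case the leg becomes a field smeared with a probability kernel $k$, plus a kernel of $L^1$-norm $O(1/\kappa)$ acting on $\delta/\delta\bar\psi-F$. The usual heat kernel estimates give
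\begin{equation}
\|k\|_2^2\lesssim\kappa^{3/2},\qquad\|k-k'\|_1\lesssim\sqrt\kappa\,(1+|y|),
\label{k}
\end{equation}
if $k$ and $k'$ belong to two legs at a distance $y$.

We treat the legs one after another. The terms with $F$ contain a single cluster, and those with a contraction to $A$ lose the sum over $z$. Both kinds are $O(g\kappa^{-1}|B|M_q)$. What remains is a sum over partial pairings, with all unpaired legs spread out. Each pair contributes $C^\kappa=C-kCk$, where $C$ is the massless free propagator, and $|C^\kappa-C|\lesssim\sqrt\kappa$.

Terms without unpaired legs drop out of the truncated expectation. For terms with four or more, Eqs.~(\ref{I1}) and (\ref{I2}) supply an extra $G$ between spread legs. By the Schwarz inequality this factor is $\lesssim\|k\|_2(1+\|\gamma\|_2)\lesssim\kappa^{3/4}g^{-1/2}$. In the terms with two unpaired legs, we replace both kernels by a standard $k$ centred at the origin, at the cost given in Eq.~(\ref{k}). This defines $\ell_0$, and the sum of the coefficients of these terms defines $c(B)$. Since $g/\kappa=\kappa^{3/4}g^{-1/2}=\eta$, Eq.~(\ref{wick}) is proved.

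The second step applies equally if $A$ is absent or has only one leg, with Eq.~(\ref{I1}) in place of Eq.~(\ref{I2}). For a product $B$ of soft legs and at most one unsmeared leg, it gives
\begin{equation}
\langle B\rangle=\langle B\rangle_\kappa+O(\eta),
\label{gauss}
\end{equation}
where $\langle\cdot\rangle_\kappa$ is the Wick sum with propagator $C^\kappa$. In the classical model (\ref{act}), with $\chi=\int_h\gamma$, it gives
\[
\int_hdz\,\langle F(z)\bar\xi(0)\rangle=-2\lambda\nu\chi+O(g\eta)\,(\chi+g^{-1}).
\]
By the equation of motion, the left side equals $1-g^2\chi$. Therefore
\begin{equation}
\chi^{-1}\lesssim g,\qquad|\nu|\lesssim\eta+\frac1{g\chi}.
\label{nu}
\end{equation}

We can now carry out the moves. A dot denotes the derivative along a move, so that $\dot\gamma$ is $-\ell$ of the derivative of the action. By Eq.~(\ref{wick}), an admissible term of size $g^2$ in this derivative can be compensated by a change of $\nu$ at a rate $O(g)$, with a remainder $O(\eta g^2M_q)$. This already settles (b) and (e). In (a) and (c), however, the derivative has terms of size $g$, and we must show that they cancel.

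Consider the vertex $\frac12g\dot U\,\bar\psi\bar\psi\psi\psi$ at a time $\tau$. We move the pair $\psi\psi$ backwards by $t_1$ with Eq.~(\ref{bbgky}). The choice of $\tau_0$ ensures that $A$ is not crossed, and the last term of Eq.~(\ref{bbgky}) gives a cluster of size $g^2$. The propagator $K_s$ of a pair starting on one site satisfies
\begin{equation}
K_{t_1}=p_{t_1}\otimes p_{t_1}-\int_0^{t_1}\!ds\int dy\;gU\,K_s(y,y)\;p_{t_1-s}(\cdot-y)\otimes p_{t_1-s}(\cdot-y).
\end{equation}
Here $0\le K_s(y,y)\le p_s(y)^2$, and $\int p_s^2\lesssim(s+g^2)^{-3/2}$. Replacing the last two kernels by $p_{t_1}\otimes p_{t_1}$ thus costs $g\int_0^{t_1} ds\,(s+g^2)^{-3/2}\sqrt s\lesssim g$, in the norm that defines the size. For constant $U$, the two-body scattering equation gives
\[
\int_0^\infty ds\int dy\,gU\,K_s(y,y)=\frac{UW/2}{1+UW/2}=1-f(U).
\]
If the nearest jump of $U(\tau)$ is a time $d$ away, the tail beyond $s=\min(d,t_1)$ shows that
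\[
K_{t_1}=f(U(\tau))\,p_{t_1}\otimes p_{t_1}+O\big(g/\sqrt{d+g^2}\,\big).
\]
The $\tau$-integral of this error is $O(g)$. The pair $\bar\psi\bar\psi$ gives a second factor $f$, and $g\dot Uf^2=\dot\lambda(\tau)$. The ladder diagrams have thus turned the bare coupling into the physical one.

The legs of the term $\dot\mu\,\bar\psi\psi$ are moved in the same way. Up to admissible operators of size $g^2$, the derivative of the action at fixed $\nu$ becomes
\begin{equation}
\int d\tau\,\dot\lambda(\tau)\int dx\,V(\hat\psi)+\dot\lambda_c\int_hV(\xi),\qquad V(\varphi)=\tfrac12:\!|\varphi|^4\!:-\,2\nu:\!|\varphi|^2\!:.
\label{first}
\end{equation}
Here $\hat\psi(\tau)=p_{t_1}*\psi(\tau-t_1)$, and its partner is $p_{t_1}*\bar\psi(\tau+t_1)$. The Wick ordering refers to $C$. It arises because the self-contractions of $\hat\psi$ and $\xi$ are precisely the constants $\bar n$ and $\bar n+h^{-3}$ in Eqs.~(\ref{mu}) and (\ref{window}).

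We now replace each leg $\varphi$ in Eq.~(\ref{first}) by the common field $\Psi=p_1*\psi(\tau_0)$, or by its partner. The equation of motion gives
\[
\varphi-\Psi=\Gamma*\Big(\frac\delta{\delta\bar\psi}-F\Big).
\]
Apart from the on-site term of $\xi$, the spatial Fourier transform of $\Gamma$ has the form $(e^{-s\epsilon}-e^{-s'\epsilon})/(1-e^{-\epsilon})$, with $t_1\le s,s'\le3$ and $\epsilon$ the rescaled kinetic energy. The pole at $\epsilon=0$ cancels, so $\Gamma$ is bounded and decays exponentially. The terms with $F$ are therefore admissible and of size $g^2$.

The contractions within a vertex cancel against the change in its Wick ordering. A contraction with $A$ gives $O(g)$ times $\Gamma$, convolved with the correlation between the other leg of $A$ and the rest of the vertex. This rest is a Wick-ordered cube, or $\nu$ times one field. By Eq.~(\ref{I1}), such terms are $O(g(1+\|\gamma\|_q))$. By Eq.~(\ref{gauss}), they are $O(g(\eta+|\nu|))$ for $q=\infty$.

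After the replacement, Eq.~(\ref{first}) is $[\int\dot\lambda(\tau)d\tau+\dot\lambda_c]\int V(\Psi)$, up to a negligible term. The bracket vanishes by construction. All that is left is an admissible operator $B$ of size $g^2$, and we choose $2\lambda\dot\nu=c(B)$. Then $\dot\nu=O(g)$, and
\begin{equation}
\|\dot\gamma\|_q\lesssim\eta\,(1+\|\gamma\|_q)\quad(q=1,2),\qquad\|\dot\gamma\|_\infty\lesssim g\,(\eta+|\nu|).
\label{flow}
\end{equation}

Changing $\tau_0$ between two moves does no harm. The bounds (\ref{hyp}) carry over by Eq.~(\ref{Gbound}). The density is independent of $\tau_0$. By Eqs.~(\ref{eom}) and (\ref{I1}), $N_0$ changes only by $O(g(1+\|\gamma\|_1))$.

In move (d) we put $D=-\dot C_t=C_t\dot{\cal L}_tC_t$. The Fourier transforms of ${\cal L}_0$ and ${\cal L}_1$ both equal $p^2+O(p^4)$, up to negligible terms. The $j$th derivatives of the Fourier transform of $D$ are therefore $O((|p|+g)^{-j})$. A dyadic decomposition in $p$ gives
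\[
|D(y)|\lesssim(1+|y|)^{-3}(1+g|y|)^{-1},\qquad\|D\|_1\lesssim1 .
\]
Applying the equation of motion to both legs of $\bar\xi\dot{\cal L}_t\xi$, as in Polchinski's flow equation \cite{Pol}, we obtain the exact identity
\begin{equation}
\frac d{dt}(\gamma-C_t)=2D*\langle F\bar\xi\rangle-\ell\Big(\int_hdy\,D(y)\bar F(y)F(0)\Big)+2\lambda\dot\nu\,\ell(|\xi|^2).
\label{pol}
\end{equation}
A term $2\lambda D(0)\ell(|\xi|^2)$ has cancelled against the derivative of $C_t(0)$ in the action. The first term on the right obeys the bounds (\ref{flow}), by Eqs.~(\ref{I1}) and (\ref{gauss}).

The second term has total weight $O(g^2)$, but the tail of $D$ gives it a large diameter. In the proof of Eq.~(\ref{wick}), the diameter entered only through terms with two unpaired legs at different points, here $0$ and $y$. Pairing the other legs of $\bar F(y)F(0)$ gives these terms a coefficient
\[
O(g^2)\big[(|\nu|+\sqrt\kappa)^2+C^\kappa(y)^2\big],\qquad C^\kappa(y)\lesssim(1+|y|)^{-1}.
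\]
Moving such a leg to the origin costs at most a factor $\min\{1,\sqrt\kappa(1+|y|)\}$. Hence Eq.~(\ref{wick}) holds, with $|B|$ replaced by $g^2$ and with an additional error $O(g^2\nu^2\|\gamma*\gamma\|_q)$.

For $q=1,2$, Eq.~(\ref{nu}) bounds this error by $O(\eta^2+\chi^{-1})\|\gamma\|_q$, where $\chi^{-1}\lesssim g$. For $q=\infty$ it is $O(g\nu^2)$. With a suitable $\dot\nu=O(g)$, the derivative of $\gamma-C_t$ therefore satisfies Eq.~(\ref{flow}) as well. Note also that $\|C_t-C_1\|_q\lesssim1$.

We now run through the chain backwards. Start from the model (\ref{cl}) with $r$ fixed by $m$, so that $\chi=(3\lambda m)^{-2}$ in thermal units. The Fourier transform of $\gamma$ is bounded by both $\chi$ and the massless propagator, which gives the first three bounds in Eq.~(\ref{hyp}). The equation of motion and Eq.~(\ref{I1}) give
\[
\chi^{-1}-2\lambda\langle|\xi|^2\rangle\le r\le\chi^{-1},
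\]
with $r$ in thermal units. This yields the fourth bound, and Eq.~(\ref{nu}) improves it to $|\nu|\lesssim\eta$. By monotonicity, the bounds (\ref{hyp}) also hold for all larger $r$, down to $\nu=-1$.

In a finite volume, the norms vary continuously along each move. As long as they stay within twice their initial bounds, augmented by $\|C_t-C_1\|_q$ in move (d), Eq.~(\ref{flow}) shows that the remaining relative change is $O(\eta)$. For small $g$ they can therefore never leave this range, and Eq.~(\ref{hyp}) holds along the whole chain. In particular, the quantum gas at its end has
\begin{equation}
N_0=\chi\,[1+O(\eta)],
\label{N0}
\end{equation}
where $\chi$ is the classical susceptibility from which we started.

To compare the densities, take the value of $r$ fixed by $m$, so that $|\nu|\lesssim\eta$ throughout. At the junction of (c) and (d), the quantum density matrix is the classical one, propagated freely for one period. Its trace gives the density $(p_1*\gamma)(0)$, in terms of the classical $\gamma$. By the equation of motion and Eq.~(\ref{gauss}), this equals $\gamma(0)-h^{-3}+O(g\eta)$. Moreover,
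\[
C_0(0)-C_1(0)=\bar n+h^{-3}-W/h+O(g^2).
\]
The $L^\infty$-bound in Eq.~(\ref{flow}) then gives, for the quantum gas,
\begin{equation}
\frac n{T^{3/2}}-\bar n=\langle|\xi|^2\rangle_{t=1}-\frac Wh+O(g\eta)=12\pi ag\,\Phi(m,u)+O(g\eta).
\label{dens}
\end{equation}

The equations for $\nu$ are ordinary differential equations whose right sides are polynomial in $\nu$. The chemical potential of the gas thus depends continuously on $r$. At the end $\nu=-1$ of our range it is below $-\lambda$. From there on downwards, $N_0$ is bounded by its free value, which is less than $1/\lambda$.

Consequently, $N_0\le(3\lambda m)^{-2}[1+O(\eta)]$ for \emph{all} chemical potentials up to the one at which Eq.~(\ref{dens}) holds, with equality at that point. The density increases with $\mu$, and $\eta=T^{1/14}$ is much smaller than $\varepsilon$, even after multiplication by logarithms. Applying these statements to $m(1\pm\varepsilon)$ proves Eq.~(\ref{main}).

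The middle member of Eq.~(\ref{main}) does not depend on $u$. Any two small couplings with $u/2\le u'\le u$ are allowed at a common temperature, for which $\varepsilon\le u^{1/9}$. Hence
\[
\Phi(m,u')\ge\Phi\big(m(1+3u^{1/9}),u\big)-2u^{1/9}.
\]
Under repeated halving of $u$, these errors form a geometric series. It follows that $\liminf_{u\to0}\Phi(m,u)$ is finite and is at least $\limsup_{u\to0}\Phi(2m,u)$. This proves Eq.~(\ref{Phic}). Equation (\ref{main}) now implies
\begin{equation}
\lim_{m\to0}\,\lim_{T\to0}\,\frac{n_m(T)-n_0(T)}{12\pi aT^2}=\Phi_c ,
\label{exact}
\end{equation}
with either upper or lower limits for $L\to\infty$ and $T\to0$. Thus $\Phi_c$ marks exactly where $TN_0$ diverges as the density is increased from the normal phase.

For any $\delta>0$, Eq.~(\ref{exact}) provides a temperature $T_*>0$ with the following property. If $T\le T_*$ and
\begin{equation}
n<n_0(T)+12\pi aT^2(\Phi_c-\delta),
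\label{cond}
\end{equation}
then $N_0$ stays bounded as $L\to\infty$.

For $T>T_*$, we keep in the density only the world line that rests on its site for one period. In the original units, Jensen's inequality gives $n\ge e^{(\mu-6-Un)/T}$. A sufficiently small density therefore requires $\mu<-T$, where there is no condensate either. Solving Eq.~(\ref{cond}) for $T$ with the help of Eq.~(\ref{n0}) produces the coefficient (\ref{c1}) and completes the proof of the bound (\ref{res}) below.

This result should be compared with the earlier rigorous bounds $5.09\,(an^{1/3})^{1/2}$ of Seiringer and Ueltschi \cite{SU} and $3.52\,(an^{1/3})^{1/2}$ of Nam, Nguyen, Stuhl and Suhov \cite{NNSS}. Those hold for general repulsive potentials in the continuum. Ours has the linear power and the exact classical coefficient, but Eqs.~(\ref{I1}) and (\ref{I2}) restrict it to on-site repulsion. For that gas it excludes the square-root law proposed in Ref.~\cite{Hu}.

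The continuum $\phi^4$-theory has previously been derived from Bose gases on a fixed torus, with an interaction that is scaled along with the temperature \cite{NZZ}. A classical limit on the lattice was obtained in infinite volume for sufficiently small interactions \cite{FKSS}. Here $U$ is fixed and arbitrary, and the estimates are uniform in the volume for every $m>0$. As a check on the ladder summation, Eqs.~(\ref{mu}) and (\ref{nu}) place the critical region at $\mu=16\pi an_0[1+o(1)]$. This agrees with the leading term found by perturbative matching \cite{AMT}.

We do not obtain a new numerical value of $c_1$. Resummation gives $1.14\pm0.11$ at five loops \cite{Kl} and $1.27\pm0.11$ at seven loops \cite{Kas}. Simulations, which take the two limits in Eq.~(\ref{Phic}) in the opposite order, give $1.32\pm0.02$ \cite{AM} and $1.29\pm0.05$ \cite{KPS}. None of these numbers enters the proof. Nor do we prove that a condensate appears immediately beyond the point (\ref{exact}), which would turn our bound into an equality. What we have established, for every fixed $0<U<\infty$ and $n\to0$, is
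\begin{equation}
\frac{\Delta T_c}{T_c^{(0)}}\le\big[c_1+o(1)\big]\,an^{1/3},
\label{res}
\end{equation}
with the finite, $U$-independent constant $c_1$ of Eq.~(\ref{c1}).

\end{document}
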